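\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Conj}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\title{On the local Fourier uniformity problem for the whole circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Tao's logarithmically averaged local $1$-Fourier uniformity conjecture for the Liouville function, in the quantitative form
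\[
\limsup_{X\to\infty}\frac1{\log X}\sum_{m\le X}\frac1m\sup_{\alpha\in\T}\Big|\frac1H\sum_{h\le H}\lambda(m+h)e^{2\pi ih\alpha}\Big|\ll H^{-1/16}.
\]
Kanigowski, Lema\'nczyk, Richter and Ter\"av\"ainen had obtained decay when $\alpha$ is confined to a closed null set. The same bound holds for unweighted averages along a set of scales of logarithmic density one. The main step is Fourier uniformity in almost all intervals of length $(\log X)^c$, for every $c>0$. This range was not known even under the generalised Riemann hypothesis. Our proofs are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

This paper settles the logarithmic form of the local Fourier uniformity conjecture for linear phases. We write $\lambda$ for the Liouville function, the completely multiplicative function equal to $-1$ at every prime.

\subsection{Local 1-Fourier uniformity}
Let $\E$ denote an unweighted average, let $\E^{\log}_{m\le X}f(m)=(\log X)^{-1}\sum_{m\le X}f(m)/m$, and let $e(x)=e^{2\pi ix}$. For $C\subset\T=\R/\Z$ put
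\[
S_H(m;C)=\sup_{\alpha\in C}\big|\E_{h\le H}\lambda(m+h)e(h\alpha)\big|,\qquad S_H(m)=S_H(m;\T).
\]
The following is the first case of a conjecture of Tao \cite{Tao17}.

\begin{Conj}\label{conj}
We have
\begin{equation}\label{eq:ces}
\lim_{H\to\infty}\limsup_{X\to\infty}\E_{m\le X}S_H(m)=0,
\end{equation}
and in particular
\begin{equation}\label{eq:log}
\lim_{H\to\infty}\limsup_{X\to\infty}\E^{\log}_{m\le X}S_H(m)=0.
\end{equation}
\end{Conj}

The analogue of \eqref{eq:log} for nilsequences of all steps is equivalent to the logarithmic Chowla and Sarnak conjectures \cite{Tao17}.

\subsection{From small sets to the whole circle}
One way to approach Conjecture~\ref{conj} is to replace $S_H(m)$ by $S_H(m;C)$. Finite sets $C$ are covered by Matom\"aki, Radziwi\l\l{} and Tao \cite{MRT15}. For logarithmic averages, McNamara \cite{McN} treated sets of box dimension less than $1$, and Huang, Xu and Ye \cite{HXY} treated sets of packing dimension less than $1$. Kanigowski, Lema\'nczyk, Richter and Ter\"av\"ainen \cite{KLRT} reached all closed sets of measure zero. They also showed that any set with an interior point is as hard as $\T$. We remove the restriction on $C$.

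\begin{Cor}\label{cor:log}
For all $H\in\N$ we have $\limsup_{X\to\infty}\E^{\log}_{m\le X}S_H(m)\ll H^{-1/16}$. In particular, \eqref{eq:log} is true.
\end{Cor}

This follows by partial summation from a statement about unweighted averages, whose qualitative version for closed null sets was proved in \cite{KLRT}.

\begin{Th}\label{th:main}
There is a set $\mathcal X\subset\N$ of logarithmic density $1$ such that, for all $H\in\N$,
\[
\limsup_{X\in\mathcal X,\ X\to\infty}\E_{m\le X}S_H(m)\ll H^{-1/16}.
\]
\end{Th}

\subsection{Intervals of polylogarithmic length}
A second approach keeps $C=\T$ and lets $H$ grow with $X$. The estimate $\E_{X<m\le2X}S_H(m)=o(1)$ was proved for $H\ge X^\eps$ in \cite{MRT20}. It was extended to $H\ge\exp((\log X)^\theta)$ with $\theta>5/8$ in \cite{MRTTZ}, with $\theta>1/2$ by Walsh \cite{W2}, and with $\theta>2/5$ by Pilatte \cite{Pil}. Under the generalised Riemann hypothesis (GRH), Walsh \cite{W3} reached $H\ge(\log X)^{\psi(X)}$ for any $\psi\to\infty$. A proof of GRH has recently been announced (see \cite{Liu}); granting it, this last range is the best one known. We go below it, using only classical zero-free regions.

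\begin{Th}\label{th:polylog}
Let $c>0$. As $X\to\infty$, we have $\E_{X<m\le2X}S_H(m)=o(1)$ uniformly for $(\log X)^c\le H\le X$.
\end{Th}

We do not prove \eqref{eq:ces}: for bounded $H$ an exceptional set of scales remains. For closed null sets that exceptional set can be removed by inserting the recent unweighted two-point Chowla theorem \cite{OAI} into the argument of \cite{KLRT}. We also do not treat nilsequences of step $2$ or more.

\subsection{Strategy of the proofs}

\subsubsection{Proof of Theorem~\ref{th:polylog}}
The general plan is that of \cite{MRT20}. Multiplicativity forces relations $p\alpha_x\approx q\alpha_y$ between the large frequencies near points $x,y$ with $x/p\approx y/q$, and these should imply $\alpha_x\approx a/r+T/x$. Walsh introduced the lifting of frequencies to larger scales \cite{W1} and showed that it can be iterated almost without loss \cite{W3}. As in \cite{Pil}, we find the formula for the frequencies at the largest scale.

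Lemma~\ref{l:lift} is our version of lifting. It preserves an operator norm and lets the number of frequencies per interval grow, so its iteration needs no expansion estimate. There are three further ingredients.
\begin{itemize}
\item There are too few primes below $H$. We therefore extract in advance a prime factor $q$ of size $(\log X)^C$, far larger than $H$. We then lengthen the intervals beyond $q$ using boundedly many small primes (Proposition~\ref{p:long}). This is modelled on the amplification of Matom\"aki and Radziwi\l\l{} \cite{MR}. A bounded number of preliminary lifts was also suggested in \cite{W3}.
\item Almost all relations involving $q$ come from a formula $a/r+T/x$ (Proposition~\ref{p:labels}). The formula is carried down from the largest scale by an error-correction argument, which rests on the fact that two different formulas agree at only $O(\log X)$ primes.
\item We do not show that $r$ and $T$ take few values. Instead we form a cubic expression which is large by positivity, but small by large value estimates of the kind used in \cite{MR} (Proposition~\ref{p:mellin}).
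\end{itemize}

\subsubsection{Proof of Theorem~\ref{th:main}}
The entropy decrement argument \cite{Tao16,TT} dilates the relevant four-point correlations by primes of size $(\log X)^c$, as in \cite[Proposition~1.7]{MRTTZ}. Controlling a single dilated correlation would require quadratic uniformity. We show that linear uniformity is enough on average over the shifts.

\section{Lemmas for Theorem~\ref{th:polylog}}

\subsection{Phase space}
Throughout this section $X$ is large, $\LL=\log X$ and $2\le M\le X$. For large $P$, the notation $p\sim P$ means that $p$ is a prime in $(P,P+P/\log P]$. There are $N=N(P)\asymp P/\log^2P$ such primes.

Give $\Omega=(0,\infty)\times\T$ the measure $d\mu=dx\,d\alpha/M$. For $v=(x,\alpha)$ and $d\in\N$, put $v/d=(x/d,d\alpha)$. This map preserves $\mu$ on any set where it is injective. The operators
\[
A_PF(v)=\E_{p\sim P}F(v/p),\qquad B_Ph(u)=\E_{p\sim P}\sum_{v:\,v/p=u}h(v)
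\]
are adjoint to one another, and the operators $A_P$ commute.

Fix a smooth $\phi\ge0$ supported in $[0,1]$ with integral $1$. For a sequence $f$ define
\[
\hat f(x,\alpha)=M\sum_n\frac{f(n)}n\,\phi\Big(M\log\frac nx\Big)e(-n\alpha),\qquad A_Pf(n)=\E_{p\sim P}\,p\one_{p\mid n}f(n/p).
\]
Then $\hat{A_Pf}=A_P\hat f$. By the triangle inequality and Parseval's identity,
\begin{equation}\label{eq:norms}
\int_0^\infty\sup_\alpha|\hat f(x,\alpha)|\frac{dx}x\le\sum_n\frac{|f(n)|}n,\qquad\|\hat f\|_2^2\ll\sum_n\frac{|f(n)|^2}n.
\end{equation}

Let $I_x=[x,e^{1/M}x)$. A set $V\subset\Omega$ is \emph{$L$-sparse} if, for each $x$, the frequencies of the points of $V\cap(I_x\times\T)$ can be covered by $L$ arcs of length $M/x$. Up to a constant factor in $L$, it suffices to check this for $x\in e^{\Z/M}$. An $L$-sparse subset of $\{x_1\le x\le x_2\}$ has measure at most $L\log(x_2/x_1)$.

\begin{Lemma}\label{l:bessel}
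Suppose $|f|\le K$ and $0<\eta\le K$. In the region $x\ge M$ we have $|\hat f|\ll K$, and the set where $|\hat f|\ge\eta$ is $O(K^2/\eta^2)$-sparse.
\end{Lemma}

\begin{proof}
Take points $(y_i,\alpha_i)$ with $y_i\in I_x$ and with the $\alpha_i$ being $M/x$-separated. The vectors $\psi_i(n)=\frac Mn\phi(M\log(n/y_i))e(n\alpha_i)$ are supported in one interval of length $O(x/M)$. Two summations by parts give $\langle\psi_i,\psi_j\rangle\ll\frac Mx(1+\frac xM\|\alpha_i-\alpha_j\|)^{-2}$. Schur's test now yields $\sum_i|\hat f(y_i,\alpha_i)|^2\ll K^2$, and both claims follow.
\end{proof}

\subsection{Graphs and their lifts}
Fix $P$. An \emph{edge} is a pair $(v,p)$ with $v\in\Omega$ and $p\sim P$. Its \emph{top} is $v$ and its \emph{bottom} is $v/p$. Sets of edges are measured by the product of $\mu$ and the uniform probability measure in $p$.

A \emph{graph} is a measurable set $E$ of edges in which distinct edges with the same bottom have distinct primes. Its edge with bottom $u$ and prime $p$, if there is one, is written $[u,p]$, and the top of this edge is written $up$. Let $\|E\|$ be the norm on $L^2(\mu)$ of the operator
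\[
B_Eh(u)=\frac1N\sum_{p:\,[u,p]\in E}h(up).
\]

A \emph{corner} of $E$ is a triple $(u;p,q)$ with $p\ne q$ and $[u,p],[u,q]\in E$. By the Chinese remainder theorem there is a unique $w$ with $w/q=up$ and $w/p=uq$. We call it the \emph{apex}. For fixed $p,q$, the correspondence between $u$ and $w$ preserves $\mu$. The norm of a set $\mathcal C$ of corners is the norm of the bilinear form
\[
(h_1,h_2)\mapsto\frac1{N^2}\sum_{p,q}\int\one_{\mathcal C}(u;p,q)\,h_1(up)h_2(uq)\,d\mu(u).
\]
We use the following facts without further comment. The first two come from the Cauchy--Schwarz inequality and the third from expanding a square.
\begin{itemize}
\item If all tops, or all bottoms, lie on at most $\theta N$ edges, then $\|E\|\le\sqrt\theta$.
\item If each $v$ equals $up$ for at most $\theta N^2$ corners $(u;p,q)\in\mathcal C$, then $\mathcal C$ has norm at most $\sqrt\theta$. The same holds with $uq$ in place of $up$.
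\item $\|E\|^2$ is at most $1/N$ plus the norm of the set of all corners.
\end{itemize}

Let $V\subset\{x\ge MP^3\}$ be $L$-sparse. An edge $(v,p)$ with $v\in V$ is \emph{resonant} if $v+(0,a/p)\in V$ for some $0<a<p$. These fractions $a/p$ are $(2P)^{-2}$-separated, so each $v$ is the top of at most $L$ resonant edges. The non-resonant edges form a graph.

\begin{Lemma}\label{l:lift}
Let $P$ be large, let $P^{-1/20}\le\kappa\le1$, and let $\ell$ be an integer with $10\le\ell\le P^{1/10}$. Let $E$ be a graph whose tops lie in an $L$-sparse set $V\subset\{x\ge MP^{3\ell}\}$, where $L\le P^{\ell/2}$. Then there is a graph $E'$, with bottoms in $V$, having the following properties.
\begin{enumerate}
\item[(i)] The tops of $E'$ form an $O(L/\kappa)$-sparse set.
\item[(ii)] For each $(w,q)\in E'$, at least $\kappa N$ corners $(u;p,q)$ of $E$ have apex $w$.
\item[(iii)] Call a corner $(u;p,q)$ of $E$ with apex $w$ \emph{closed} if $(w,p),(w,q)\in E'$. The corners that are not closed have norm $O(\sqrt\kappa)$.
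\end{enumerate}
In particular, $\|E\|^2\le\|E'\|^2+O(\sqrt\kappa)$.
\end{Lemma}

\begin{proof}
We construct $E'$ separately over each $I_x$ with $x\in e^{\Z/M}$. For each $p\sim P$, cover the frequencies of $V$ over $I_{x/p}$ by at most $L$ disjoint arcs $J$ of length at most $pM/x$. Call $\nu=(p,J)$ a \emph{node}, and call the $p$ arcs making up $\{\beta:p\beta\in J\}$ its \emph{branches}. They have length at most $P^{-3\ell}$ and are translates of each other by multiples of $1/p$.

\emph{Claim.} Every non-empty set $\mathcal S$ of nodes contains a node $\nu$ with a branch $b$ such that the nodes of $\mathcal S$ having a branch that meets a branch of $\nu$ other than $b$ involve at most $\kappa N$ primes.

Suppose not. Start from any $\nu_1\in\mathcal S$, with prime $p_1$, and any branch $b_1$ of it. Given $\nu_i$ and $b_i$, choose $\nu_{i+1}\in\mathcal S$, with a prime $p_{i+1}\notin\{p_1,\dots,p_i\}$, and a branch $b_{i+1}$ of it that meets a branch of $\nu_i$ other than $b_i$. For $i\le\ell$ there are at least $\kappa N/2$ choices of $p_{i+1}$, and we keep one continuation for each. The branch $b_{\ell+1}$ lies within $O(\ell P^{-3\ell})$ of
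\[
b_1+\sum_{i\le\ell}\frac{a_i}{p_i}\qquad\text{for some }0<a_i<p_i.
\]
Two such sums are either equal modulo $1$ or $(2P)^{-2\ell}$-separated. So walks ending at the same node and branch have the same sum, and hence the same set $\{p_1,\dots,p_\ell\}$. There are at most $LP^2$ branches, whence $(\kappa N/2)^\ell\le\ell!\,LP^2$. This is false, because $\kappa N/(2\ell)\ge P^{4/5}$. The claim is proved.

Use the claim to remove the nodes one at a time. This orders the nodes, and gives each node $\nu$ a \emph{preferred} branch and a set $\mathcal B(\nu)$ of at most $\kappa N$ primes. Any later node with a branch meeting a non-preferred branch of $\nu$ has its prime in $\mathcal B(\nu)$.

For $w=(y,\beta)$ with $y\in I_x$ and $w/q\in V$, let $\nu(w,q)$ be the node with prime $q$ one of whose branches contains $\beta$. Call the edge $(w,q)$ preferred if this is the preferred branch. The preferred edges form a graph. Let $E'$ consist of the preferred edges $(w,q)$ for which at least $\kappa N$ corners $(u;p,q)$ have apex $w$ and have $(w,p)$ preferred.

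Property (ii) is then clear. The frequency of a top of $E'$ lies in at least $\kappa N$ of the preferred branches, of which there are at most $LN$. This gives (i).

For (iii), consider a corner $(u;p,q)$ with apex $w$ that is not closed. It suffices to show that, possibly after exchanging $p$ and $q$, there are $O(\kappa N)$ choices for $p$ once $v=up=w/q$ and $q$ are given. If both $(w,p)$ and $(w,q)$ are preferred, we may assume that $(w,q)\notin E'$, and the definition of $E'$ gives the bound. Otherwise, we may assume that $\nu(w,q)$ precedes $\nu(w,p)$.
\begin{itemize}
\item If $(w,q)$ is not preferred, then $p\in\mathcal B(\nu(w,q))$. This node is determined by $v$ and $q$.
\item If $(w,q)$ is preferred, then $v$ and $q$ determine $w$. Among the non-preferred edges $(w,q_0)$, take the one whose node is earliest. As $(w,p)$ is not preferred, we have $p\in\{q_0\}\cup\mathcal B(\nu(w,q_0))$.
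\end{itemize}
This proves (iii). Finally, for $h_1,h_2\ge0$ the form of the closed corners is at most $\langle B_{E'}^*h_1,B_{E'}^*h_2\rangle$, which gives the last assertion.
\end{proof}

\subsection{Passing to longer intervals}
In this subsection $X\to\infty$ along a sequence, all objects depend on $X$, and $\lim$ is taken along a fixed non-principal ultrafilter. We assume that $P\to\infty$ and $P^{100}\le X/M$.

A function $h$ on $\Omega$ is \emph{admissible of level $j$} if it is supported on $1-o(1)\le x/(XP^{j-1})\le3+o(1)$, and if there is a constant $K$, independent of $X$, with the following property. On every $I_x\times\T$ we have $|h|\le\sum_ic_i\one_{J_i}(\alpha)$ for some arcs $J_i$ of length $M/x$ and some $c_i\ge0$ with $\sum_ic_i\le K$. Such functions are bounded in $L^1$ and in $L^\infty$.

\begin{Prop}\label{p:long}
Let $h$ be admissible of level $1$, and fix $k\in\N$ and $\eta>0$. There is an admissible $h'$ of level $k$ with $\lim\|B_Ph-B_P^kh'\|_2<\eta$.
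\end{Prop}

\begin{proof}
Write $B=B_P$. Let $\mathcal H_j$ be the Hilbert space obtained by separating and completing the admissible functions of level $j$ under $\lim\langle\cdot,\cdot\rangle$. Bounded functions with $O(1)$-sparse support are dense in $\mathcal H_j$. Indeed, $\{|h|\ge\theta\}$ is $O(K/\theta)$-sparse, and the rest of $h$ has squared norm at most $\theta\|h\|_1$.

Let $j\ge1$. The operator $B$ maps admissible functions of level $j$ to admissible functions of level $j-1$. Since the fractions $a/p$ are separated,
\[
\|Bh\|_2^2\le\E_{p\sim P}\sum_{0\le a<p}\int|h(x,\alpha)h(x,\alpha+a/p)|\,d\mu\le\|h\|_2^2+K\|h\|_1/N.
\]
So $B$ induces contractions $\mathcal H_j\to\mathcal H_{j-1}$. Let $B^*\colon\mathcal H_j\to\mathcal H_{j+1}$ denote the Hilbert space adjoint. We claim that
\begin{equation}\label{eq:hypo}
\|Bh\|\le\|B^*h\|\qquad(h\in\mathcal H_j).
\end{equation}

We may assume that $h$ is bounded and supported on an $O(1)$-sparse set $V$. Let $E$ be the graph of non-resonant edges with top in $V$. The function $Bh-B_Eh$ is bounded and has $L^1$ norm $O(1/N)$, so it is negligible. Apply Lemma~\ref{l:lift} with $\ell=10$ and a small fixed $\kappa$, and let $W$ be the set of tops of $E'$.

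Expand $\|B_Eh\|_2^2$ as an integral over corners. Corners with apex outside $W$ are not closed. For $w\in W$, all but $O(N)$ of the pairs $(p,q)$ with $w/p,w/q\in V$ come from a corner with apex $w$. Therefore $g=\one_WA_Ph$ satisfies
\[
\|Bh\|_2^2=\|g\|_2^2+O(\sqrt\kappa\,\|h\|_2^2)+o(1).
\]
The function $g$ is admissible of level $j+1$, and $\|g\|_2^2=\langle h,Bg\rangle$. Hence $\|g\|\le\|B^*h\|$. Letting $\kappa\to0$ proves \eqref{eq:hypo}.

Now $\mathcal H_j=\overline{B\mathcal H_{j+1}}\oplus\ker B^*$, and $B$ kills the second summand by \eqref{eq:hypo}. Thus $B^j\mathcal H_j\subset\overline{B^{j+1}\mathcal H_{j+1}}$ for all $j\ge1$, and the proposition follows.
\end{proof}

\subsection{The structure of the frequencies}
Fix $0<\eps<1/10$. For $v=(x,\alpha)$ and $T\in\R$, let $r(v,T)$ be the order of $\alpha-T/x$ in $\T$. We call $T$ a \emph{label} of $v$ if
\[
|T|\le X^4\quad\text{and}\quad r(v,T)\le X^\eps.
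\]
We say that $T$ \emph{explains} the edge $(v,p)$ if $r(v,T)$ is finite and not divisible by $p$. A \emph{labelling} is a measurable, partially defined choice of a label for each point. An undefined value explains nothing. Each point has finitely many labels, so the choices below can be made measurably.

\begin{Prop}\label{p:labels}
There is $C=C(\eps)$ with the following property. Let $\LL^C\le P\le X^{1/10}$, and let $U,V$ be $\LL^{100}$-sparse subsets of $\{MP^{50}\le x\le X^2\}$. Then there are labellings $T_U,T_V$ such that every edge $(v,p)$ with $v\in V$ and $v/p\in U$, outside a set of measure at most $\LL^{-100}$, satisfies $T_V(v)=T_U(v/p)$ and is explained by this number.
\end{Prop}

When the orders are finite we have $r(v/p,T)=r(v,T)/\gcd(r(v,T),p)$. This gives the first two of the following facts.
\begin{enumerate}
\item[(a)] A label of $v$ is a label of $v/p$. A label of $v/p$ that explains $(v,p)$ is a label of $v$.
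\item[(b)] If $(u;p,q)$ has apex $w$, then $T$ explains $[u,q]$ if and only if it explains $(w,q)$.
\item[(c)] Let $u=(x,\alpha)$, with $x\ge1$, be a bottom of a graph. Consider the numbers $T$ with $|T|\le X^4$ and $r(u,T)\le X$. Any two of them explain $O(\LL)$ common edges at $u$. If $\theta^2N\ge\LL^2$, at most $2/\theta$ of them explain $\theta N$ or more edges at $u$.
\end{enumerate}
For (c), suppose that $T\ne T'$ both explain $[u,p]$. Then $(T-T')/(px)$ is a rational number with denominator prime to $p$. So $p$ divides the numerator of $(T-T')/x$, a non-zero integer of size at most $2X^6$. The second assertion follows by inclusion--exclusion.

Given a graph and a parameter $\kappa$, call a label of $u$ \emph{popular} if it explains at least $\kappa^2N$ edges with bottom $u$. The next lemma says that popular labels rarely compete.

\begin{Lemma}\label{l:rigid}
Let $E$ and $\kappa$ be as in Lemma~\ref{l:lift}, with $P\le X^{1/10}$ and $\kappa^6N\ge\LL^2$. Suppose each edge $[u,q]\in E$ is assigned a popular label $T[u,q]$ of $u$ that explains it. Then the corners $(u;p,q)$ for which $T[u,q]$ does not explain $[u,p]$ have norm $O(\sqrt\kappa)$.
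\end{Lemma}

\begin{proof}
Take $E'$ from Lemma~\ref{l:lift}. It suffices to show that, for each $v$, only $O(\kappa N^2)$ of the corners in question are closed and have $up=v$.

Let $\mathcal T_v$ be the set of $T$ with $|T|\le X^4$ and $r(v,T)\le X$ that explain at least $\kappa^3N$ edges of $E'$ with bottom $v$. By (c), $|\mathcal T_v|\le2\kappa^{-3}$. So at most $\kappa N$ primes $p$ divide some $r(v,T)$ with $T\in\mathcal T_v$, and these primes contribute at most $\kappa N^2$ corners.

Take any other $p$ with $(v,p)\in E$, and put $u=v/p$. Let $T$ be a popular label of $u$ that does not explain $[u,p]$. Then $p$ divides $r(v,T)$, and $r(v,T)\le X$. Hence $T$ explains fewer than $\kappa^3N$ edges of $E'$ with bottom $v$. By (b), fewer than $\kappa^3N$ closed corners $(u;p,q)$ have $T[u,q]=T$. By (c), $u$ has at most $2\kappa^{-2}$ popular labels, so $p$ contributes at most $2\kappa N$ corners.
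\end{proof}

\begin{Lemma}\label{l:oneside}
Let $\LL^C\le P\le X^{1/10}$, with $C$ large in terms of $\eps$. Let $E$ be a graph whose tops lie in $\{MP^{50}\le x\le X^3\}$, and whose tops and bottoms form $\LL^{2000}$-sparse sets. Then there is a labelling $T_E$ such that the edges $[u,p]\in E$ not explained by $T_E(u)$ have measure at most $\LL^{-2000}$.
\end{Lemma}

\begin{proof}
Put $\kappa=\LL^{-20000}$ and $L_j=(C_0/\kappa)^{j+1}$, where $C_0\ge1$ is the constant in Lemma~\ref{l:lift}(i). Let $k$ be minimal with $P^k\ge X^5$. For $0\le j\le k$, say that a graph has \emph{height} $j$ if its tops form an $L_j$-sparse subset of $\{MP^{50+j}\le x\le X^3(2P)^j\}$. Lemmas~\ref{l:lift} and~\ref{l:rigid} apply to such graphs, with $\ell=\lfloor(50+j)/3\rfloor$.

Let $\gamma_j$ be the supremum of the norms of graphs of height $j$ that have no popular labels. We first show that $\gamma_0\ll\LL\kappa^{1/4}$.

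\emph{Step 1: $\gamma_k\ll\sqrt\kappa$.} Take a graph of height $k$ without popular labels. Delete all edges at tops lying on fewer than $\kappa N$ edges, do the same for bottoms, and repeat indefinitely. The deleted edges form two graphs of norm at most $\sqrt\kappa$. In the remaining graph $G$, every top and every bottom lies on at least $\kappa N$ edges.

We show that every top $v=(x,\alpha)$ of $G$ has a label. Let $s$ be minimal with $P^s\ge X^2$, and put $D=(2P)^s\le X^{5/2}$. There are at least $(\kappa N)^{2s}$ walks in $G$ that start at $v$ and go down and up alternately, $s$ times each. Such a walk is determined by its sequence of primes. Let $d'$ and $d$ be the products of its downward and upward primes. Then $d,d'\le D$, and the walk ends at a top $(xd/d',\alpha')$ with $d\alpha'=d'\alpha$.

The tops are covered by $O(ML_k\LL)$ boxes $I_y\times J$ with $|J|=M/y$. So for some box and some $d$, the number of values of $d'$ that occur is
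\[
\gg\frac{(\kappa N)^{2s}}{s!^2\,DML_k\LL}\ge X^{-\eps/2}\frac DM.
\]
Here we used $s,k\ll\LL/(C\log\LL)$. These values of $d'$ lie in an interval of length $O(D/M)$, so two of them differ by some $r$ with $1\le r\le X^\eps$. Then $\|r\alpha\|\le dM/y\le2DM/x$. As $2DM\le X^4$, the point $v$ has a label.

A bottom of $G$ has at most one label. Indeed, it has $x\ge X^5$, while $(T-T')/x$ has denominator at most $X^{2\eps}$ for any two labels $T,T'$. By (a), the label of a bottom is also the label of every adjacent top. This label explains $(v,p)$ unless $p\mid r(v,T)$. Thus every top lies on at most $\LL$ unexplained edges, and by hypothesis every bottom lies on fewer than $\kappa^2N$ explained edges. So $\|G\|\le\sqrt{\LL/N}+\kappa$, which completes Step~1.

\emph{Step 2: $\gamma_j\le\gamma_{j+1}+O(\kappa^{1/4})$ for $j<k$.} Let $G$ have height $j$ and no popular labels. Its lift $G'$ from Lemma~\ref{l:lift} has height $j+1$.

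No label $T$ of a bottom $v$ of $G'$ explains $\kappa N$ edges at $v$. For otherwise Lemma~\ref{l:lift}(ii) and the pigeonhole principle give a prime $p$ such that, for at least $\kappa^2N$ of these edges $(w,q)$, the triple $(v/p;p,q)$ is a corner of $G$ with apex $w$. By (a) and (b), $T$ would then be a popular label of $v/p$ in $G$.

Let $G_1'$ consist of the edges of $G'$ explained by a popular label of their bottom, and let $G_2'=G'\setminus G_1'$. Then $G_2'$ has no popular labels, so $\|G_2'\|\le\gamma_{j+1}$. Assign popular labels to the edges of $G_1'$ as in Lemma~\ref{l:rigid}. By the previous paragraph, the corners $(v;p,q)$ for which $T[v,q]$ explains $[v,p]$ have norm at most $\sqrt\kappa$. The other corners have norm $O(\sqrt\kappa)$ by Lemma~\ref{l:rigid}. Hence $\|G_1'\|\ll\kappa^{1/4}$. Since $\|G\|\le\|G'\|+O(\kappa^{1/4})$, Step~2 is complete.

\emph{Step 3: the labelling.} Split $E=E_1\cup E_2$ in the same way. The sets of tops and of bottoms have measure $O(\LL^{2001})$, so $E_2$ has measure $O(\gamma_0\LL^{2001})$.

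Let $T_E(u)$ be a popular label of $u$ explaining as many edges as possible, if $u$ has one. Assign it to every edge it explains, and assign popular labels to the other edges of $E_1$. Let $b(u)N$ be the number of these other edges at $u$.

At least $b(u)^2N^2/2$ corners $(u;p,q)$ of $E_1$ are of the kind bounded in Lemma~\ref{l:rigid}. If $T_E(u)$ explains at least $b(u)N/2$ edges, take $[u,q]$ explained by it and $[u,p]$ not. Otherwise every assigned label explains fewer than $b(u)N/2$ edges, and we take both edges among those that $T_E(u)$ does not explain. Hence $\int b^2\,d\mu\ll\sqrt\kappa\LL^{2001}$, and $\int b\,d\mu\ll\kappa^{1/4}\LL^{2001}$ by Cauchy--Schwarz. The unexplained edges therefore have measure $O(\kappa^{1/4}\LL^{2002})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:labels}]
The resonant edges with top in $V$ have measure $O(\LL^{201}/N)$ and may be discarded. Let $E$ be the graph of the remaining edges from $V$ to $U$. Let $E'$ be its lift with $\kappa=\LL^{-1000}$ and $\ell=10$. Apply Lemma~\ref{l:oneside} to both graphs, and set $T_U=T_E$ and $T_V=T_{E'}$.

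Call $[u,p]\in E$ bad unless $T_U(u)$ and $T_V(up)$ are defined and equal. Let $b(u)N$ be the number of bad edges at $u$. Consider a corner $(u;p,q)$ with apex $w$ and with $[u,p]$ bad. Suppose that it is closed, that $T_U(u)$ explains $[u,q]$, and that $T_V(up)$ explains $(w,q)$. By (b), two distinct numbers then explain $(w,q)$. By (c), this leaves $O(\LL)$ choices for $q$. Bounding the three other kinds of corners by Lemmas~\ref{l:lift} and~\ref{l:oneside}, we get
\[
\int b^2\,d\mu\ll(\LL/N+\LL^{-500})\mu(V)+\LL^{-2000}\ll\LL^{-399}.
\]
Since $\mu(U)\ll\LL^{101}$, the bad edges have measure $O(\LL^{-149})$.
\end{proof}

\subsection{A Dirichlet polynomial estimate}
Let $\tilde\Omega$ be the set of pairs $(v,T)$ with $T$ a label of $v$. We give it the product of $\mu$ and counting measure. Let $\Theta$ be the set of points of $\T$ of order at most $X^\eps$. In the coordinates $(x,T,\theta)$, where $\theta=\alpha-T/x\in\Theta$, the measure is $\frac{dx}x\frac{dT}M$ times counting measure. Put
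\[
\tilde A_Qg(v,T)=\E_{q\sim Q}\one_{q\nmid r(v,T)}\,g(v/q,T).
\]
The point $(v/q,T)$ has coordinates $(x/q,T,q\theta)$, so $\tilde A_Q$ is a contraction on $L^2(\tilde\Omega)$.

\begin{Prop}\label{p:mellin}
Let $0<\sigma<1/10$, let $\eps$ be small in terms of $\sigma$, and let $C$ be large in terms of $\eps$. Suppose that
\[
\LL^C\le Q\le X^{1/10},\qquad X^\sigma\le R_1,R_2\le X^{1/10},\qquad X^{1/2}\le Y\le X.
\]
Put $f=\lambda\one_{[Y,10Y]}$. Let $F^*$ be a finite convex combination of the functions $v\mapsto A_{R_1}A_{R_2}\hat f(v/d)$ with $d\in\N$, and assume that $|F^*|\le\LL^8$. Then, for all $g_1,g_2\in L^2(\tilde\Omega)$,
\[
\int_{\tilde\Omega}F^*\cdot\overline{\tilde A_Qg_1}\cdot\tilde A_Qg_2\ll_\sigma\LL^{-50}\|g_1\|_2\|g_2\|_2.
\]
\end{Prop}

\begin{proof}
Let $\mathcal Mg(t)=\int g(x)x^{-it}\,dx/x$ be the Mellin transform in $x$, with $T$ and $\theta$ fixed. Substituting $z=M\log(n/x)$ gives $\mathcal M\hat f(t)=S(\theta,t)\Psi_T(t)$, where
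\[
S(\theta,t)=\sum_n\frac{f(n)e(-n\theta)}{n^{1+it}},\qquad\Psi_T(t)=\int\phi(z)e(-Te^{z/M})e^{itz/M}\,dz.
\]
We have $|\Psi_T|\le1$, and integration by parts gives $\Psi_T(t)\ll(X^4/|t|)^{10}$. It follows that $|\mathcal MF^*(t)|\le\Phi(t)|\Psi_T(t)|$, where
\[
\Phi(t)=\max_{\theta\in\Theta}\big|\E_{p_1\sim R_1}\E_{p_2\sim R_2}(p_1p_2)^{-it}S(p_1p_2\theta,t)\big|\ll1.
\]

Let $|t|\le X^5$ and $r\le X^\eps$. Expand $b\mapsto S(b/r,t)$ in the characters of $(\Z/r\Z)^\times$. We claim that all its coefficients are $O(\LL^{-100})$. For $r>\LL^{300}$ this holds because the Gauss sums $\sum_b\bar\chi(b)e(-nb/r)$ have mean square $\varphi(r)$ in $n$, which gives the bound $O(\varphi(r)^{-1/2})$. For $r\le\LL^{300}$ we split $n$ into residue classes and use the classical estimate
\[
\sum_{n\le y}\lambda(n)\chi(n)n^{-it}\ll_Ay\LL^{-A}\qquad(X^{1/3}\le y\le10X,\ |t|\le X^5),
\]
valid for every $A$ and all $\chi$ of modulus at most $\LL^A$. It follows from the Vinogradov--Korobov zero-free region for $L(s,\chi)$ (see \cite{Kh}) and Siegel's theorem. Consequently
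\[
\Phi\ll\LL^{-100}(\Phi_1+\Phi_2),\qquad\Phi_i(t)=\max_{r\le X^\eps}\sum_{\chi\bmod r}\big|\E_{p\sim R_i}\chi(p)p^{-it}\big|^2.
\]

We bound $\Phi_i$ by the method of Hal\'asz and Montgomery. There is $\gamma=\gamma(\sigma)>0$ such that
\[
\sum_{R_i<n\le2R_i}\chi(n)n^{it}\ll_\sigma\frac{R_i\one_{\chi\text{ principal}}}{1+|t|}+R_iX^{-3\gamma}
\]
for $|t|\le2X^5$ and $\chi$ of modulus at most $X^{2\eps}$. To see this, split into residue classes. Compare with an integral if $|t|\le R_i^{1/2}$, and otherwise use van der Corput's derivative tests \cite[Chapter~8]{IK}.

Take $1$-separated points $t_1,\dots,t_J\in[-X^5,X^5]$, and let $r_j$ attain the maximum in $\Phi_i(t_j)$. Consider the vectors $\chi(n)n^{-it_j}$ on $(R_i,2R_i]$, where $j\le J$ and $\chi$ has modulus $r_j$. Given $\chi$ and $j'$, the product $\chi\bar\chi'$ is principal for at most one $\chi'$ modulo $r_{j'}$. So the Gram matrix of these vectors has absolute row sums $O(R_i\LL+JR_iX^{\eps-3\gamma})$. Taking $\eps\le\gamma/4$, we obtain
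\[
\sum_{j\le J}\Phi_i(t_j)\ll\LL^3+JX^{-2\gamma}.
\]
If all the $\Phi_i(t_j)$ exceed $X^{-\gamma}$, the last term can be absorbed into the left side. So $\Phi_i$ has integral $O(\LL^3)$ over the part of $[-X^5,X^5]$ where it exceeds $X^{-\gamma}$. We conclude that, uniformly in $T$ and $\theta$,
\begin{equation}\label{eq:split}
|\mathcal MF^*(t)|\le\Phi^\sharp(t)+X^{-\gamma}\one_{|t|\le X^5},\qquad\text{where }\int_\R\Phi^\sharp\ll\LL^{-97}.
\end{equation}

Let $\mathcal T$ be the set of $t\in\R$ such that $|\E_{q\sim Q}\chi(q)q^{-it}|\ge\LL^{-100}$ for some $\chi$ of modulus at most $X^\eps$. Let $s$ be minimal with $Q^s\ge X^5$. Apply the mean value theorem \cite[Theorem~9.1]{IK} to the $s$th power of this polynomial. It shows that $\mathcal T$ meets every interval of length $2X^5$ in a set of measure
\begin{equation}\label{eq:T}
\ll X^{2\eps}\LL^{200s}(2Q)^ss!\,N(Q)^{-s}\le X^{3\eps}.
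\end{equation}

On the Mellin side, $\tilde A_Q$ acts on functions of the $\theta$ of order $r$ as a normal operator with eigenvalues $\E_{q\sim Q}\chi(q)q^{-it}$, where $\chi$ runs modulo $r$. Hence $\tilde A_Qg_i$ is within $\LL^{-100}\|g_i\|_2$ of its projection $G_i$ to the Mellin frequencies in $\mathcal T$. As $|F^*|\le\LL^8$, we may replace $\tilde A_Qg_i$ by $G_i$. For fixed $T$ and $\theta$,
\[
\int F^*\overline{G_1}G_2\frac{dx}x=\frac1{4\pi^2}\iint_{\mathcal T^2}\mathcal MF^*(t_1-t_2)\,\overline{\mathcal MG_1(t_1)}\,\mathcal MG_2(t_2)\,dt_1\,dt_2.
\]
By \eqref{eq:split}, \eqref{eq:T} and Schur's test, this form has norm $O(\LL^{-97}+X^{3\eps-\gamma})$. Integrating over $T$ and $\theta$ and applying Cauchy--Schwarz finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{th:polylog}}

\subsection{Extracting four primes}
Suppose that the theorem fails for some $c\le1$. Put $H_0=\LL^{c/2}$ and $M=X/H_0$. For $X<m\le2X$ and $H\le X$ we have
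\[
\sum_{m<n\le m+H}\lambda(n)e(-n\alpha)=\int_m^{m+H}\hat\lambda(x,\alpha)\,dx+O(H_0).
\]
So there is $\delta>0$ with $\int_X^{3X}\sup_\alpha|\hat\lambda(x,\alpha)|\,dx/x\ge\delta$ along a sequence $X\to\infty$. The function $|\hat\lambda|$ is bounded and $O(H_0)$-Lipschitz in $\alpha$. Hence $V_0=\{X\le x\le3X,\ |\hat\lambda|\ge\delta/4\}$ has measure $\gg\delta^2$. By Lemma~\ref{l:bessel}, the function $h=\one_{V_0}\hat\lambda$ is admissible of level $1$. It satisfies $\langle\hat\lambda,h\rangle\ge\delta_1$ for some $\delta_1\gg\delta^4$.

Let $\rho>0$ be small in terms of $\delta$, and put $\sigma=\rho^2/100$. Choose $\eps$, and then $C$, so that Propositions~\ref{p:labels} and~\ref{p:mellin} apply. Set
\[
Z_1=H_0^{1/200},\qquad Z_2=\LL^{C/\rho},\qquad Z_3=X^{\rho/100},\qquad Z_4=X^{1/20}.
\]
Cover $(Z_i^\rho,Z_i]$ by consecutive intervals $(P,P+P/\log P]$. Let $\mathbf A_i$ be the convex combination of the corresponding $A_P$ with weights proportional to $(\log P)^{-2}$, and let $w_i=\mathbf A_i1$.

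These four operators involve disjoint sets of primes, so $\mathbf A_1\mathbf A_2\mathbf A_3\mathbf A_4\lambda=\lambda w_1w_2w_3w_4$. Over a full period the $w_i$ are independent, with mean $1$ and variance $O(1/\log(1/\rho))$. Since $(Z_1Z_2Z_3Z_4)^2\le X^{1/2}$, expanding the square gives
\[
\sum_{X\le n\le4X}\frac{|w_1w_2w_3w_4(n)-1|^2}n\ll\frac1{\log(1/\rho)}.
\]
By \eqref{eq:norms} and the pigeonhole principle, some $P\in[Z_1^\rho,Z_1]$ therefore satisfies
\[
|\langle F_0,B_Ph\rangle|\ge\delta_1/2,\qquad\text{where }F_0=\mathbf A_2\mathbf A_3\mathbf A_4\hat\lambda.
\]
The same computation shows that $F_0$ has $L^2$ norm $O(1)$ on $X/(2P)\le x\le4X/P$. From now on, implied constants may depend on $c$ and $\delta$.

\subsection{Lengthening the intervals}
Fix $k$, independent of $X$, with $P^{k-1}\ge Z_2^{60}$. By Proposition~\ref{p:long}, there is an admissible $h'$ of level $k$ such that $|\langle A_P^kF_0,h'\rangle|\ge\delta_1/4$ along a subsequence. Note that $\rho,\eps$ and $C$ were chosen before $k$. The size of $h'$ depends on $k$, but this will affect only implied constants.

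By the pigeonhole principle there are $Q,R_1,R_2$, in the ranges of $\mathbf A_2,\mathbf A_3,\mathbf A_4$ respectively, such that
\begin{equation}\label{eq:corr}
|\langle F^*,h'\rangle|\gg1,\qquad\text{where }F^*=A_P^kA_QA_{R_1}A_{R_2}\hat f.
\end{equation}
Here $f=\lambda\one_{[Y,10Y]}$ with $Y=X/(2PQR_1R_2)$, since no other values of $\lambda$ enter the inner product.

For $R\in\{Q,R_1,R_2\}$ and $n\le X^2$ we have $A_R1(n)\ll\LL^2$. So the sequence $A_QA_{R_1}A_{R_2}f$ is $O(\LL^6)$, and it is supported on $n\asymp X/P$. As $A_P^k$ is an averaging operator on $\Omega$, Lemma~\ref{l:bessel} gives $F^*\ll\LL^6$. Thus Proposition~\ref{p:mellin} applies to $F^*$.

We have $F^*=A_Q\hat{f_1}$, where $f_1=A_P^kA_{R_1}A_{R_2}f$. This sequence is supported on $n\asymp XP^{k-1}/Q$ and satisfies
\[
f_1(n)\ll\LL^4(\log P)^{2k}\omega_P(n)^k,
\]
where $\omega_P(n)$ counts the primes $p\sim P$ dividing $n$. Every moment of $\omega_P$ on this range is bounded. So we can write $f_1=f_2+f_3$ with $|f_2|\le\LL^5$ and $\sum_n|f_3(n)|/n\ll\LL^{-200}$. Put $F=\hat{f_2}$. By \eqref{eq:norms},
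\begin{equation}\label{eq:tail}
\int\sup_\alpha|F^*-A_QF|\frac{dx}x\ll\LL^{-200}.
\end{equation}

Let $K=\LL^8$ and $\eta=K^{-3}$. Then $\|F\|_\infty$, $\|F\|_2$ and $\|A_QF\|_\infty$ are at most $K$. By Lemma~\ref{l:bessel}, the sets
\[
U=\{|F|\ge\eta\},\qquad V=\{|A_QF|\ge2\eta\}
\]
are $\LL^{100}$-sparse. They lie in $\{MQ^{50}\le x\le X^2\}$. From \eqref{eq:corr}, \eqref{eq:tail} and H\"older's inequality we get
\begin{equation}\label{eq:cube}
\int_V|A_QF|^3\,d\mu\gg1.
\end{equation}

\subsection{The contradiction}
Apply Proposition~\ref{p:labels} to $U$ and $V$, with the primes $q\sim Q$. On $\tilde\Omega$ define
\[
g_1(u,T)=F(u)\one_U(u)\one_{T=T_U(u)},\qquad g_2=|g_1|.
\]
Both have norm at most $K$. Let
\[
\Gamma(v)=\sum_T\overline{\tilde A_Qg_1(v,T)}\,\tilde A_Qg_2(v,T),
\]
the sum being over the labels of $v$. Then $\|\Gamma\|_1\le K^2$, and Proposition~\ref{p:mellin} gives $\int F^*\Gamma\,d\mu=o(1)$.

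Given $u$ and $q$, at most one edge $(v,q)$ with bottom $u$ is explained by $T_U(u)$. Hence $\frac xM\int_\T|\Gamma(x,\alpha)|\,d\alpha\le K^2\LL^{100}$ for every $x$. By \eqref{eq:tail} we may therefore replace $F^*$ by $A_QF$. The complement of $V$ then contributes at most $2\eta K^2$, so
\begin{equation}\label{eq:small}
\int_VA_QF\cdot\Gamma\,d\mu=o(1).
\end{equation}

On the other hand, by (a),
\[
\Gamma(v)=\E_{q,q'\sim Q}\,\overline{(\one_UF)(v/q)}\,(\one_U|F|)(v/q')\,\iota(v,q,q').
\]
Here $\iota=1$ if $T_U(v/q)=T_U(v/q')$ and this number explains both $(v,q)$ and $(v,q')$, and $\iota=0$ otherwise. By Proposition~\ref{p:labels}, replacing $\iota$ by $1$ changes the integral in \eqref{eq:small} by $O(K^3\LL^{-100})$. Thus
\[
\int_VA_QF\cdot\overline{A_Q(\one_UF)}\cdot A_Q(\one_U|F|)\,d\mu=o(1).
\]
On $V$ we have $|A_Q(\one_UF)-A_QF|\le\eta\le|A_QF|/2$. So the integrand has real part at least $|A_QF|^3/4$. This contradicts \eqref{eq:cube}, and Theorem~\ref{th:polylog} is proved.\qed

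\section{Proof of Theorem~\ref{th:main}}

In this section $H$ is fixed, and implied constants are absolute. Put
\[
\mathcal U_d(n)=\frac1{H^3}\int_\T\Big|\sum_{j\le H}\lambda(n+dj)e(j\alpha)\Big|^4d\alpha\in[0,1],\qquad u_d(Y)=\E_{n\le Y}\mathcal U_d(n).
\]
Then $\mathcal U_p(pn)=\mathcal U_1(n)$. The square of the exponential sum has at most $2H$ Fourier coefficients, so
\begin{equation}\label{eq:sup}
S_H(n)^4\le2\,\mathcal U_1(n).
\end{equation}

\subsection{Lemmas for Theorem~\ref{th:main}}
The first lemma is the entropy decrement argument of \cite{Tao16}, in the form given in \cite[Section~4]{TT}, carried out at a single scale.

\begin{Lemma}\label{l:entropy}
If $Y$ is large in terms of $H$, then
\[
\sum_{p\le\sqrt{\log Y}}\frac{|u_1(Y/p)-u_p(Y)|^2}p\ll H.
\]
\end{Lemma}

\begin{proof}
Let $\mathbf n$ be a uniformly random integer in $[1,Y]$. For $2^m\le2\sqrt{\log Y}$, put
\[
\mathbf X_m=(\lambda(\mathbf n+j))_{1\le j\le4H2^m},\qquad\mathbf Y_m=(\mathbf n\bmod p)_{p\le2^m}.
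\]
These variables take $Y^{o(1)}$ values. Up to errors $O(Y^{-1/2})$, which we omit, their entropies are unchanged when $\mathbf n$ is shifted by $4H2^m$, and the residues of $\mathbf n$ are uniform and independent.

Splitting $\mathbf X_{m+1}$ into two halves gives $\mathbf H(\mathbf X_{m+1}|\mathbf Y_{m+1})\le2\mathbf H(\mathbf X_m|\mathbf Y_{m+1})$. So the quantities $\Delta_m=\mathbf H(\mathbf X_m|\mathbf Y_m)-\mathbf H(\mathbf X_m|\mathbf Y_{m+1})$ satisfy $\sum_m2^{-m}\Delta_m\ll H$, by telescoping. By the chain rule and the independence of the residues,
\[
\sum_{2^m<p\le2^{m+1}}\mathbf I(\mathbf X_m:\mathbf n\bmod p)\le\Delta_m.
\]

For such $p$, let $\mathbf j\in[1,p]$ satisfy $p\mid\mathbf n+\mathbf j$. Then $\mathcal U_p(\mathbf n+\mathbf j)$ is a function of $\mathbf X_m$ and $\mathbf n\bmod p$, and its mean is $u_1(Y/p)$. If these two variables were independent, its mean would be $u_p(Y)$. By Pinsker's inequality, $|u_1(Y/p)-u_p(Y)|^2\ll\mathbf I(\mathbf X_m:\mathbf n\bmod p)$. Summing over $p$ and $m$ gives the lemma.
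\end{proof}

The next lemma is what allows us to avoid quadratic uniformity. Below, $\sum^*_{h,k}$ runs over $|h|,|k|\le H$ with $hk(h+k)\ne0$.

\begin{Lemma}\label{l:three}
For all $H,W\in\N$ there is $\eta>0$ such that the following holds for large $P$. For $0<|j|\le2H$, let $F_j\colon\Z\to[-1,1]$ satisfy $|\sum_{n\in\mathcal A}F_j(n)|\le\eta P$ for all arithmetic progressions $\mathcal A\subset[-20HP,20HP]$. Let $J\subset(P,2P]$ be a progression of difference $W$. Then
\[
\sideset{}{^*}\sum_{h,k}\Big|\frac W{P^2}\sum_{n\le P}\sum_{d\in J}F_h(n+dh)F_k(n+dk)F_{h+k}(n+d(h+k))\Big|\ll H^{3/2}.
\]
\end{Lemma}

\begin{proof}
It suffices to prove the bound in the limit along an ultrafilter, for a sequence of data with $P\to\infty$ and $\eta\to0$. Identify the integers $|n|<P'/2$ with $\Z/P'\Z$, where $P'\in[20HP,40HP]$ is prime.

Fix $\tau>0$, and let $\Sigma$ be the set of frequencies at which some $F_j$ has a normalised Fourier coefficient of size at least $\tau$. Convolve each $F_j$ with the probability kernel proportional to $\prod_{\xi\in\Sigma}|1+e(\xi n)|^{2s}$. If $s$ is large in terms of $\tau$ and $H$, this changes every Fourier coefficient by at most $\tau$ and increases none in size. Three-term averages are controlled by the largest Fourier coefficient of any one of the functions. So the effect on our sum is negligible when $\tau$ is small in terms of $H$ and $W$.

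We now work with the convolved functions, still called $F_j$. They are trigonometric polynomials with boundedly many terms, and $|F_j|\le1$.

Let $G$ be the group of sequences $(\xi_P)$ in $\T$, modulo those for which $P\|m\xi_P\|$ has a finite limit for some fixed $m\in\N$. This is a vector space over $\mathbb Q$. Grouping frequencies by their classes, write $F_j=\sum_{\xi\in G}F_{j,\xi}$. The hypothesis on progressions gives $F_{j,0}=o(1)$. Moreover, uniformly in $n$,
\begin{equation}\label{eq:ptwise}
\sum_{\xi\in G}|F_{j,\xi}(n)|^2\le1+o(1).
\end{equation}
To see this, average the inequality $|F_j(n+m\ell)|^2\le1$ over $\ell\le\theta P$, with $m$ fixed and sufficiently divisible. Then let $P\to\infty$, and afterwards $\theta\to0$.

Summing geometric series in $n$ and $d$, we see that a triple of classes contributes $o(1)$ unless
\[
\xi_1+\xi_2+\xi_3=0\quad\text{and}\quad h\xi_1+k\xi_2+(h+k)\xi_3=0.
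\]
The solutions are $(h\xi,-k\xi,(k-h)\xi)$ with $\xi\in G$, and we may assume $\xi\ne0$.

Fix $n$ and $d$, and put $a_j(\xi)=|F_{j,\xi}(n+dj)|$. For $\xi\ne0$ the map $(h,k)\mapsto(h+k,(k-h)\xi)$ is injective. So \eqref{eq:ptwise} gives $\sum^*_{h,k}a_{h+k}((k-h)\xi)^2\ll H$. By Cauchy--Schwarz and \eqref{eq:ptwise} again,
\begin{multline*}
\sum_{\xi\ne0}\sideset{}{^*}\sum_{h,k}a_h(h\xi)a_k(-k\xi)a_{h+k}((k-h)\xi)\\
\ll\sqrt H\sum_\xi\Big(\sum_ha_h(h\xi)^2\Big)^{1/2}\Big(\sum_ka_k(-k\xi)^2\Big)^{1/2}\ll H^{3/2}.
\end{multline*}
Averaging over $n$ and $d$ completes the proof.
\end{proof}

\begin{Lemma}\label{l:dilated}
Let $c>0$. If $Y$ is large in terms of $H$ and $c$, and $(\log Y)^c\le P\le\log Y$, then $\E_{P<p\le2P}\,u_p(Y)\ll H^{-1/4}$.
\end{Lemma}

\begin{proof}
Put $\mathrm{cor}(a,b)=\E_{n\le Y}\lambda(n)\lambda(n+a)\lambda(n+b)\lambda(n+a+b)$. For $d\le2P$, expanding the fourth power gives
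\[
u_d(Y)=\sideset{}{^*}\sum_{h,k}\omega_{h,k}\,\mathrm{cor}(dh,dk)+O(1/H),
\]
with weights $0\le\omega_{h,k}\le H^{-2}$ that do not depend on $d$.

We first remove the primes, as in the proof of \cite[Theorem~3.2]{TT}. Let $W=\prod_{p\le w}p$. By the theorem of Green, Tao and Ziegler \cite{GT1,GT2,GTZ}, the function $\frac{\varphi(W)}W\Lambda(W\cdot+b)-1$ has $U^4[D]$ norm tending to $0$ as $D\to\infty$ and then $w\to\infty$, uniformly in $b\le W$ coprime to $W$. By the generalised von Neumann inequality \cite[Lemma~5.2]{TT}, a weighted average of four-point correlations with difference $Wd+b$ is bounded by a constant times the $U^4$ norm of the weight, plus $o(1)$. The constant does not depend on $W$.

So, for a suitable $w=w(H)$, we may replace the primes by the integers $d\in(P,2P]$ coprime to $W$, at a cost of $O(1/H)$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
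\sideset{}{^*}\sum_{h,k}\big|\E_{d\in J_0}\mathrm{cor}(dh,dk)\big|^2\ll H^{3/2}
\end{equation}
for each set $J_0=\{d\in(P,2P]:d\equiv b\bmod W\}$.

Remove the factor $\lambda(n)$ by Cauchy--Schwarz. Call the two copies of the difference $d$ and $d+t$, and replace $n$ by $n_0+n$ with $n\le P$. The left side of \eqref{eq:goal} is then bounded, up to a constant factor and an error $o(1)$, by an average of the sum in Lemma~\ref{l:three}. The average is over $n_0\le Y$ and the multiples $t$ of $W$ with $|t|\le P$, and the data are
\[
F_j(n)=\lambda(n_0+n)\lambda(n_0+n+tj),\qquad J=J_0\cap(J_0-t).
\]
Here we put $\lambda(n)=0$ for $n\le0$. For each $j$ and each progression $\mathcal A\subset[-20HP,20HP]$, Parseval's identity gives
\[
\sum_{|t|\le P}\Big|\sum_{n\in\mathcal A}F_j(n)\Big|^2\le|\mathcal A|\sup_\alpha\Big|\sum_{|n|\le22HP}\lambda(n_0+n)e(n\alpha)\Big|^2.
\]
By Theorem~\ref{th:polylog}, the right side is $o(P^3)$ on average over $n_0$. Up to $\eta P/2$ elements, every such progression agrees with one of boundedly many. Hence the hypothesis of Lemma~\ref{l:three} holds for all but a proportion $o(1)$ of the pairs $(n_0,t)$. This proves \eqref{eq:goal}.
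\end{proof}

\subsection{Conclusion of the proof}
Let $c>0$ be small and $X$ large. Let $\mathcal S$ be the set of primes in the dyadic intervals $(P,2P]$, where $P$ runs over the powers of $2$ in $[(\log X)^c,(\log X)^{1/3}]$. Write $\E'$ for the average over $p\in\mathcal S$ with weights proportional to $1/p$. We have $\sum_{p\in\mathcal S}1/p\gg\log(1/c)$.

Since $\mathcal U_p\ge0$, we have $u_p(yp)\ll u_p(2yP)$ for $P<p\le2P$. By Lemma~\ref{l:dilated}, there is an absolute constant $C_1$ with $\E'u_p(yp)\le C_1H^{-1/4}$ for all $X^c\le y\le X$. For these $y$,
\[
\big(u_1(y)-C_1H^{-1/4}\big)_+\le\E'|u_1(y)-u_p(yp)|.
\]
Integrate against $dy/y$ and substitute $Y=yp$. Lemma~\ref{l:entropy} and Cauchy--Schwarz give
\[
\limsup_{X\to\infty}\frac1{\log X}\int_1^X\big(u_1(y)-C_1H^{-1/4}\big)_+\frac{dy}y\ll c+\Big(\frac H{\log(1/c)}\Big)^{1/2}.
\]
Letting $c\to0$, we see that $\mathcal E_H=\{Y\in\N:u_1(Y)>2C_1H^{-1/4}\}$ has logarithmic density $0$.

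This holds for every $H$. If $Y_H$ grows quickly enough with $H$, the set
\[
\mathcal X=\N\setminus\bigcup_{H\ge1}\big(\mathcal E_H\cap[Y_H,\infty)\big)
\]
has logarithmic density $1$. For $X\in\mathcal X$ with $X\ge Y_H$, H\"older's inequality and \eqref{eq:sup} give
\[
\E_{m\le X}S_H(m)\le(2u_1(X))^{1/4}\ll H^{-1/16}.
\]
This proves Theorem~\ref{th:main}, and with it Corollary~\ref{cor:log}.\qed

\end{document}
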